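# Average linkage rounds the hierarchical correlation clustering LP within a factor 6.7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic 6.7-approximation for hierarchical correlation clustering, improving the factor 25.7846 of An, Kao, Lee and Lee. The algorithm solves the standard linear program and runs average linkage on the solution with a fixed threshold. The guarantee holds separately for every layer and every merge. From this stronger statement we also obtain the first constant-factor approximations for fitting ultrametrics and tree metrics in the $L_p$ norm for fixed $1<p<\infty$. For least-squares ultrametric fitting the factor is below 13.89.

## 1. Problems and results

Let $V$ be a set of $n$ points. We write $ab$ for an unordered pair of distinct points, and $z_+=\max\{z,0\}$.

**Hierarchical correlation clustering (HCC).** For each layer $t=1,\dots,\ell$ we are given a weight $\delta_t\ge0$ and labels $\sigma^t_{ab}\in\{0,1\}$. Label $0$ means "$+$" (together) and label $1$ means "$-$" (apart). We seek partitions $\mathcal P^1,\dots,\mathcal P^\ell$ of $V$, each refining the next. The goal is to minimize the sum over $t$ of $\delta_t$ times the number of pairs on which $\mathcal P^t$ disagrees with $\sigma^t$.

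A *chain* is a sequence $x^1\ge x^2\ge\dots\ge x^\ell$ of pseudometrics on $V$ with values in $[0,1]$. Solutions of HCC are exactly the $\{0,1\}$-valued chains. The standard relaxation [2] is

$$
\min\Big\{\sum_t\delta_t\sum_{ab}|x^t_{ab}-\sigma^t_{ab}|\ :\ x\text{ is a chain}\Big\}.\tag{LP}
$$

Its objective is affine in $x$ because the labels are $0$ or $1$.

**$L_p$ numerical taxonomy.** Given positive rational numbers $D_{ab}$, find an ultrametric (or a tree metric) $U$ minimizing $\|U-D\|_p$. Cavalli-Sforza and Edwards [4] posed this problem for $p=2$ in 1967.

### Previous results

Ailon and Charikar [2] rounded (LP) within a factor $O(\log n\log\log n)$. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup [5] obtained the first constant factor, which exceeds 1000. An, Kao, Lee and Lee [3] reduced it to **25.7846**. These bounds also apply to $L_1$ ultrametric fitting.

For $1<p<\infty$, Ailon and Charikar gave the factor $O((\log n\log\log n)^{1/p})$. Whether anything better is possible, in particular for $p=2$, is left open in [5].

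To our knowledge these are the best previous bounds for the general problems. Smaller factors are known for very few layers. Examples are $k+2$ for $L_1$ ultrametric fitting with $k$ distinct distances [2], and $1.387$ for a single layer [7].

### New results

Throughout, $c=6.7$.

**Theorem 1.** HCC has a deterministic polynomial-time $6.7$-approximation algorithm. More precisely, any chain $x$ can be rounded, without looking at the labels or weights, to a $\{0,1\}$-valued chain $\hat x$ such that

$$
\sum_{ab}|\hat x^t_{ab}-\sigma^t_{ab}|\le c\sum_{ab}|x^t_{ab}-\sigma^t_{ab}|\qquad\text{for every layer }t.
$$

In particular, the integrality gap of (LP) is at most $6.7$.

**Theorem 2.** Fix a rational $p\ge1$ and $\varepsilon>0$. Then $L_p$ ultrametric fitting has a deterministic polynomial-time $(\rho_p+\varepsilon)$-approximation algorithm, where

$$
\rho_p=\frac1{(1+1/c)^{1/p}-1}<7.19\,p .
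$$

Here $\rho_1=6.7$ and $\rho_2<13.89$. For $p=1$ one may take $\varepsilon=0$.

For every $p$, a polynomial-time $\alpha$-approximation for $L_p$ ultrametric fitting yields a $(3+o(1))\alpha$-approximation for $L_p$ tree-metric fitting. This is the reduction of Agarwala et al. [1] in the form given in [5].

**Corollary.** $L_p$ tree-metric fitting has a polynomial-time $(3+o(1))(\rho_p+\varepsilon)$-approximation. This gives $20.1+o(1)$ for $p=1$ and at most $41.7+o(1)$ for $p=2$.

Apart from this reduction, the only outside result we use is that linear programs can be solved in polynomial time.

### Method and credit

As in [3, 5], we build the hierarchy bottom-up from an LP solution. We replace their pre-clustering and cores by classical average linkage [12].

The main point is that every Lipschitz function has exponential tails on an average-linkage cluster. This is an inequality of John–Nirenberg type [8]. Our stopping argument is a version of F. Riesz's rising sun lemma, which Klemes [9] and Korenovskii [10] used to obtain sharp constants for functions of bounded mean oscillation. Induction along admissible segments is also familiar from Bellman-function proofs [11]. We prove everything we need directly.

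## 2. The algorithm

Set $\theta=14/67$, so that $c\theta=7/5$. For nonempty $A,B\subseteq V$, let $x^t(A,B)$ be the average of $x^t_{ab}$ over $a\in A$ and $b\in B$.

> **Input:** a chain $x^1\ge\dots\ge x^\ell$.
>
> Start with the partition into singletons. In round $t=1,\dots,\ell$:
>
> 1. While two distinct current clusters $A,B$ satisfy $x^t(A,B)\le\theta$, merge them. The order is arbitrary.
> 2. Record the current partition as $\mathcal P^t$.

The algorithm runs in polynomial time, and each partition refines the next. Let $\hat x^t_{ab}=1$ if $\mathcal P^t$ separates $a$ from $b$, and $\hat x^t_{ab}=0$ otherwise.

A *block* is the set $A\times B$ of pairs between two clusters $A,B$ that are either merged with each other at some step or are distinct clusters of $\mathcal P^\ell$. Every pair lies in exactly one block, and each $\hat x^t$ is constant on each block.

**Theorem 3 (blockwise rounding).** For every chain $x$, every block $R$, every layer $t$ and every $\sigma\in\{0,1\}^R$,

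$$
\sum_{ab\in R}|\hat x^t_{ab}-\sigma_{ab}|\le c\sum_{ab\in R}|x^t_{ab}-\sigma_{ab}| .
$$

Summing over the blocks gives the inequality in Theorem 1. Applying it to an optimal solution of (LP) gives the approximation ratio. Sections 3–5 prove Theorem 3, and Section 6 deduces Theorem 2.

## 3. Linked measures

In Sections 3 and 4, $d$ is any pseudometric on $V$. "Lipschitz" means $1$-Lipschitz for $d$, and "measure" means probability measure on $V$. For functions $f$ on $V$ and $F$ on $V\times V$, write

$$
\mu(f)=\sum_a\mu(a)f(a),\qquad F(\mu,\nu)=\sum_{a,b}\mu(a)\nu(b)F(a,b).
$$

Let $\mathcal L_0$ be the set of point masses. Let $\mathcal L_{k+1}$ be the union of all line segments $[\mu_0,\mu_1]$ with $\mu_0,\mu_1\in\mathcal L_k$ and $d(\mu_0,\mu_1)\le1$. A measure is *linked* if it lies in some $\mathcal L_k$.

By bilinearity and induction on $k$,

$$
d(\mu,\mu)\le1\qquad\text{for every linked }\mu .\tag{1}
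$$

In particular $\mathcal L_k\subseteq\mathcal L_{k+1}$. So any mixture of two linked measures $\mu_0,\mu_1$ with $d(\mu_0,\mu_1)\le 1$ is linked.

We will take $d=x^t/\theta$, for which the uniform measure on each cluster formed by round $t$ is linked. Including whole segments in the definition lets us stop exactly at a threshold.

**Lemma 4 (stopping).**

(a) Let $F,G:V\to\mathbb R$. Suppose that $F(a)\ge0$ whenever $G(a)\ge0$, and that $\mu(F)\ge0$ for every linked $\mu$ with $\mu(G)=0$. Then $\mu(F)\ge0$ for every linked $\mu$ with $\mu(G)\ge0$.

(b) Let $F,G:V\times V\to\mathbb R$. Suppose that $F(a,b)\ge0$ whenever $G(a,b)\ge0$, and that $F(\mu,\nu)\ge0$ for all linked $\mu,\nu$ with $G(\mu,\nu)=0$. Then $F(\mu,\nu)\ge0$ for all linked $\mu,\nu$ with $G(\mu,\nu)\ge0$.

*Proof.* (a) We prove the claim for $\mu\in\mathcal L_k$ by induction on $k$. The case $k=0$ is a hypothesis.

Let $\mu$ lie on a defining segment $[\mu_0,\mu_1]$ of $\mathcal L_{k+1}$, with $\mu(G)\ge0$. One endpoint, say $\mu_0$, has $\mu_0(G)\ge0$, so $\mu_0(F)\ge0$ by induction. If also $\mu_1(G)\ge0$, then $\mu_1(F)\ge0$ and we are done.

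Otherwise the segment contains a unique $\mu_*$ with $\mu_*(G)=0$, and $\mu\in[\mu_0,\mu_*]$. The measure $\mu_*$ is linked, so $\mu_*(F)\ge0$ by hypothesis. Hence $\mu(F)\ge0$.

(b) Applying (a) in the first variable proves the claim when $\nu$ is a point mass. Now fix a linked $\mu$ and apply (a) in the second variable. ∎

The next lemma is the heart of the analysis.

**Lemma 5.** If $\mu$ is linked, $f\ge0$ is Lipschitz and $\mu(f)\le1$, then $\mu(f^2)\le2\mu(f)$.

*Proof.* We use induction on the number of distinct positive values of $f$ on $V$, proving the claim for all $\mu$ at once. If there are no positive values, the claim is trivial.

Let $J(z)=2z-z^2$, which is nonnegative on $[0,1]$. By Lemma 4(a) with $F=J\circ f$ and $G=1-f$, it suffices to treat the case $\mu(f)=1$. Define

$$
I(r)=\mu\big(J((f-r)_+)\big).
$$

We must show that $I(0)=2-\mu(f^2)$ is nonnegative.

If $r$ is a positive value of $f$, then $(f-r)_+$ is Lipschitz, has mean at most $1$, and has fewer distinct positive values than $f$. So $I(r)\ge0$ by induction.

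Draw $a,a'$ independently from $\mu$. By symmetry and (1),

$$
\begin{aligned}
\mathbb E\,I(f(a'))&=\mathbb E\,J\big((f(a)-f(a'))_+\big)\\
&=\mathbb E|f(a)-f(a')|-\tfrac12\mathbb E(f(a)-f(a'))^2\\
&\le 1-\big(\mu(f^2)-1\big)=I(0).
\end{aligned}
$$

The left side is at least $\Pr[f(a')=0]\cdot I(0)$. Since $\mu(f)=1$, this probability is less than $1$. Therefore $I(0)\ge0$. ∎

**Lemma 6 (exponential tails).** Let $\mu$ be linked, let $f\ge0$ be Lipschitz, and suppose $m=\mu(f)\le1$.

(a) For $r\ge0$, we have $\mu((f-r)_+^2)\le2me^{-r}$.

(b) For $k\ge0$, we have $\mu((f-k)_+)\le\frac m2e^{1-k}$. For $0\le k\le1$, we also have $\mu((f-k)_+)\le m(1-k/2)$.

(c) Let $H:[0,\infty)\to\mathbb R$ be $C^1$ and piecewise $C^2$, with $H''$ bounded, nonnegative and nondecreasing. Then

$$
\mu(H\circ f)\le(1-m)H(0)+m\int_0^\infty H(z)e^{-z}\,dz .
$$

*Proof.* (a) Put $M(r)=\mu((f-r)_+^2)$. Lemma 5 applied to $(f-r)_+$ gives

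$$
M(r)\le2\mu((f-r)_+)=-M'(r).
$$

Thus $e^rM(r)$ is nonincreasing, and $M(0)\le2m$.

(b) For $k\ge1$, use $z_+\le\frac14(z+1)_+^2$ and (a) with $r=k-1$.

The function $k\mapsto\mu((f-k)_+)$ is convex, equals $m$ at $0$, and is at most $m/2$ at $1$. On $[0,1]$ it is therefore at most $m(1-k/2)$. This in turn is at most $\frac m2e^{1-k}$.

(c) The inequality is an equality for affine $H$. For $H(z)=(z-r)_+^2$ with $r\ge0$ it is (a). Every $H$ in the statement can be written as

$$
H(z)=H(0)+H'(0)z+\tfrac12\int_{[0,\infty)}(z-r)_+^2\,d\kappa(r),
$$

where $\kappa$ is the nonnegative finite Stieltjes measure with $\kappa([0,r])=H''(r+)$. The claim follows by linearity. ∎

## 4. Two linked measures at distance one

We first restate the tail bound in terms of the mean.

**Lemma 7.** Let $\mu$ be linked and $f$ Lipschitz. Suppose that $\mu(|f-r|)\le w\le1$ for some real $r$. Then for every real $s$, with $y=\mu(f)-s$,

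$$
\mu((f-s)_+)\le y_++\tfrac14e^{\,w-|y|}.
$$

*Proof.* We must bound

$$
\Gamma=\mu((f-s)_+)-y_+=\min\{\mu((f-s)_+),\ \mu((s-f)_+)\}.
$$

Negating $f$, $r$ and $s$ changes neither $\Gamma$ nor $|y|$, so assume $k=s-r\ge0$. Put $u=\mu((f-r)_+)$ and $v=\mu((r-f)_+)$. Then

$$
u+v\le w,\qquad y=u-v-k.
$$

We apply Lemma 6(b) to $(f-r)_+$, whose mean is $u\le1$.

*Case $y\le0$.* Using $2u\le e^{2u-1}$,

$$
\Gamma\le\tfrac u2e^{1-k}\le\tfrac14e^{2u-k}=\tfrac14e^{u+v+y}\le\tfrac14e^{w-|y|}.
$$

*Case $y>0$.* Here $k<u\le1$. Put $z=2v+k=u+v-y$, so that $0\le z\le w-y$. Then

$$
\Gamma\le u(1-\tfrac k2)-y=\tfrac z2+\tfrac12k(1-u)\le\tfrac z2+\tfrac18\le\tfrac14e^z\le\tfrac14e^{w-|y|}.
$$

We used $k(1-u)\le u(1-u)\le\frac14$ and $e^z\ge1+z+z^2/2\ge2z+\frac12$. ∎

**Proposition 8.** If $\mu,\nu$ are linked and $d(\mu,\nu)=1$, then for independent $a\sim\mu$ and $b\sim\nu$,

$$
K:=\mathbb E\big(d(a,b)-\tfrac{11}4\big)_+\le\tfrac17 .
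$$

*Proof.* Write $s=11/4$. The function $\alpha(b)=\sum_a\mu(a)d(a,b)$ is Lipschitz, and $\nu(\alpha)=1$. Choose $o\in V$ minimizing $\alpha$, and put $w=\alpha(o)\in[0,1]$. Then $g=\alpha-w$ is nonnegative and Lipschitz, with $\nu(g)=1-w$. Define

$$
Y(b)=\alpha(b)-s=w-s+g(b).
$$

**Step 1: average over $a$.** Fix $b$, and let $f=d(\cdot,b)$ and $r=d(o,b)$. The triangle inequality gives $|f(a)-r|\le d(a,o)$, so $\mu(|f-r|)\le w$. Applying Lemma 7 and averaging over $b$,

$$
K\le\nu\big(Y_++\tfrac14e^{w-|Y|}\big).
$$

Let $L(y)=y_++\frac12e^{-|y|}$ and $\lambda=e^w/2$. The integrand equals $\lambda L(Y)+(1-\lambda)Y_+$. Hence

$$
K\le\lambda\,\nu(L(Y))+(1-\lambda)_+\,\nu(Y_+).\tag{2}
$$

**Step 2: average over $b$.** Lemma 6(b), applied to $\nu$ and $g$, gives

$$
\nu(Y_+)\le\tfrac e2(1-w)e^{w-s}.\tag{3}
$$

To bound $\nu(L(Y))$, consider the quadratic

$$
q(y)=\frac{1+3/e}4+\frac y2+\frac{1-1/e}4\,y^2 .
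$$

The difference $\chi=q-L$ is even, and $\chi'(0)=\chi'(1)=\chi(1)=0$. For $y>0$ we have $\chi'''(y)=\frac12e^{-y}>0$, so $\chi'$ is convex on $[0,\infty)$. Thus $\chi'\le0$ on $[0,1]$ and $\chi'\ge0$ on $[1,\infty)$. It follows that $q\ge L$ everywhere, with tangency at $\pm1$.

Define

$$
\tilde L(y)=\begin{cases}\frac12e^y,&y\le-1,\\ q(y),&y\ge-1.\end{cases}
$$

Then $\tilde L\ge L$, and $\tilde L$ is $C^1$. Its second derivative is bounded and nonnegative. It is also nondecreasing, because $\frac1{2e}\le\frac{1-1/e}2$.

So Lemma 6(c) applies to $g$ and $H(z)=\tilde L(w-s+z)$. We have $H(0)=\frac12e^{w-s}$. Splitting the integral at $z_0=s-1-w>0$,

$$
\begin{aligned}
\int_0^\infty H(z)e^{-z}dz&=\tfrac12e^{w-s}z_0+e^{-z_0}\int_0^\infty q(z-1)e^{-z}dz\\
&=\tfrac12e^{w-s}z_0+e^{-z_0}\,\frac{1+1/e}2\\
&=\tfrac12e^{w-s}(s-w+e).
\end{aligned}
$$

With $m=1-w$, Lemma 6(c) now gives

$$
\nu(L(Y))\le\tfrac12e^{w-s}\big(w^2+(s+e)(1-w)\big).\tag{4}
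$$

Substituting (3) and (4) into (2),

$$
e^sK\le\tfrac14e^{2w}\big(w^2+(s+e)(1-w)\big)+\big(1-\tfrac12e^w\big)_+\,\tfrac e2(1-w)e^w.\tag{5}
$$

**Step 3: maximize over $w$.** Since $e^{11/4}/7>2.234$, it suffices to show that the right side of (5) is at most $2.232$.

Suppose first that $0\le w\le\ln2$. Then the right side equals

$$
\Phi(w)=\tfrac14e^{2w}\big(w^2+\tfrac{11}4(1-w)\big)+\tfrac e2(1-w)e^w .
$$

Its derivatives are

$$
\begin{aligned}
\Phi'(w)&=\tfrac14e^{2w}\big(2w^2-\tfrac72w+\tfrac{11}4\big)-\tfrac e2we^w,\\
\Phi''(w)&=\tfrac14e^{2w}(4w^2-3w+2)-\tfrac e2(1+w)e^w.
\end{aligned}
$$

On this interval $4w^2-3w\le0$, and $e^w-e(1+w)$ decreases from its initial value $1-e$. Therefore

$$
\Phi''(w)\le\tfrac12e^w\big(e^w-e(1+w)\big)\le\tfrac12(1-e)<-0.85 .
$$

Also

$$
\Phi(\tfrac12)=\frac{13e}{32}+\frac{e^{3/2}}4<2.225,\qquad
|\Phi'(\tfrac12)|=\frac{e^{3/2}}4-\frac{3e}8<0.102 .
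$$

Taylor's theorem at $1/2$ gives $\Phi(w)\le2.225+0.102^2/1.7<2.232$.

Suppose now that $\ln2<w\le1$. The second term of (5) vanishes. Since $w\in[2/3,1]$, we have $w^2\le(5w-2)/3$. Also $s+e<11/2$. So the right side of (5) is at most

$$
\tfrac1{24}e^{2w}(29-23w)\le\tfrac{23}{48}e^{35/23}<2.2,
$$

where the maximum is attained at $w=35/46$. ∎

## 5. Proof of Theorem 3

For $z\in[0,1]$ define

$$
\psi(z)=\min\{cz-1,\ c(1-z)\},\qquad \varphi(z)=\min\{cz,\ c(1-z)-1\}.
$$

For either label $\sigma\in\{0,1\}$,

$$
c|z-\sigma|-|1-\sigma|\ge\psi(z),\qquad c|z-\sigma|-|0-\sigma|\ge\varphi(z).\tag{6}
$$

Thus $\psi$ is the worst-case surplus of a separated pair at LP distance $z$, and $\varphi$ is that of a joined pair.

**Lemma 9.** Let $x$ be a pseudometric with values in $[0,1]$, and let $\mu,\nu$ be linked for $d=x/\theta$. Draw $a\sim\mu$ and $b\sim\nu$ independently.

(a) If $x(\mu,\nu)\ge\theta$, then $\mathbb E\,\psi(x_{ab})\ge0$.

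(b) If $x(\mu,\nu)\le\theta$, then $\mathbb E\,\varphi(x_{ab})\ge0$.

*Proof.* We have $\psi\ge0$ on $[\theta,1]$ and $\varphi\ge0$ on $[0,\theta]$. By Lemma 4(b), with $G=x-\theta$ for (a) and $G=\theta-x$ for (b), we may assume $x(\mu,\nu)=\theta$.

(a) The two linear pieces of $\psi$ meet at $\frac{c+1}{2c}=\frac{77}{134}=\frac{11}4\theta$. Hence

$$
\psi(z)=cz-1-2c\big(z-\tfrac{11}4\theta\big)_+ .
$$

By Proposition 8,

$$
\mathbb E\,\psi(x_{ab})=c\theta(1-2K)-1\ge\tfrac75\cdot\tfrac57-1=0 .
$$

(b) On $[0,1]$ we have $2\varphi(z)\ge\psi(z)+1-3z$. Indeed,

$$
2cz\ge(cz-1)+1-3z,\qquad 2c(1-z)-2\ge c(1-z)+1-3z,
$$

the second because $c\ge3$. Taking expectations and using (a) gives $2\,\mathbb E\,\varphi(x_{ab})\ge1-3\theta>0$. ∎

**Proof of Theorem 3.** Fix $t$ and put $d=x^t/\theta$. If $A$ and $B$ were merged in a round $t'\le t$, then

$$
x^t(A,B)\le x^{t'}(A,B)\le\theta.\tag{7}
$$

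The uniform measure on $A\cup B$ is a mixture of the uniform measures on $A$ and $B$. By induction over the merges, the uniform measure on every cluster that has appeared by the end of round $t$ is linked for $d$.

Let $R=A\times B$ be a block.

Suppose $\hat x^t=0$ on $R$. Then $A$ and $B$ were merged by the end of round $t$. By (7) and Lemma 9(b), $\sum_{ab\in R}\varphi(x^t_{ab})\ge0$.

Suppose $\hat x^t=1$ on $R$. Then $A$ and $B$ are unions of clusters of $\mathcal P^t$. So $R$ is a disjoint union of sets $A'\times B'$, where $A',B'$ are distinct clusters of $\mathcal P^t$. Each has $x^t(A',B')>\theta$, since round $t$ ended. Lemma 9(a), applied to each of them, gives $\sum_{ab\in R}\psi(x^t_{ab})\ge0$.

In both cases, summing (6) over $R$ proves the theorem. ∎

This also completes the proof of Theorem 1.

## 6. Fitting in the $L_p$ norm

For $p>1$, a mistake at a given layer costs different amounts on different pairs, so the layerwise bound of Theorem 1 does not apply directly. Theorem 3 lets us weight the layers differently in each block, which suffices.

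### The relaxation and its rounding

Let $S=\{s_1<\dots<s_\ell\}$ be a set of positive heights, and let $x$ be a chain with $x^\ell=0$. Put $x^0_{ab}=1$. For each pair, let $Z_{ab}$ be a random variable that equals $s_t$ with probability $x^{t-1}_{ab}-x^t_{ab}$. Then $\Pr[Z_{ab}>s_t]=x^t_{ab}$. Define $\Lambda(x)\ge0$ by

$$
\Lambda(x)^p=\sum_{ab}\mathbb E|Z_{ab}-D_{ab}|^p=\sum_{ab}\sum_t(x^{t-1}_{ab}-x^t_{ab})\,|s_t-D_{ab}|^p .
$$

Minimizing $\Lambda(x)^p$ is a linear program of the kind used in [2]. Every ultrametric $W$ with values in $S$ gives a feasible chain $x^t_{ab}=\mathbf 1[W_{ab}>s_t]$, for which $\Lambda(x)=\|W-D\|_p$.

Run the algorithm of Section 2 on $x$. Since $x^\ell=0$, it ends with $\mathcal P^\ell=\{V\}$. Let $U_{ab}=s_t$, where $t$ is the first layer in which $a$ and $b$ are together. Then $U$ is an ultrametric, and it is constant on each block.

**Proposition 10.** For every real $p\ge1$, we have $\|U-D\|_p\le\rho_p\,\Lambda(x)$.

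*Proof.* Let $R$ be a block, and let $h$ be the value of $U$ on $R$. For every real $r$,

$$
\sum_{ab\in R}\big|\mathbf 1[h>r]-\mathbf 1[D_{ab}>r]\big|\le c\sum_{ab\in R}\mathbb E\big|\mathbf 1[Z_{ab}>r]-\mathbf 1[D_{ab}>r]\big|.\tag{8}
$$

If $r<s_1$, this is trivial, because $h$ and all $Z_{ab}$ exceed $r$. Otherwise let $t$ be the largest index with $s_t\le r$. On $R$ we have $\mathbf 1[h>r]=\hat x^t_{ab}$ and $\Pr[Z_{ab}>r]=x^t_{ab}$. So (8) is Theorem 3 with $\sigma_{ab}=\mathbf 1[D_{ab}>r]$.

Multiply (8) by $p|r-h|^{p-1}$ and integrate over $r$. On the left, the pair $ab$ contributes $|D_{ab}-h|^p$.

On the right, the integral runs over the interval between $D_{ab}$ and $Z_{ab}$. Since $|r-h|\le|D_{ab}-h|+|r-D_{ab}|$, it is at most

$$
\big(|D_{ab}-h|+|Z_{ab}-D_{ab}|\big)^p-|D_{ab}-h|^p .
$$

Sum over all blocks and write $E=\|U-D\|_p$. Minkowski's inequality for the norm $(\sum_{ab}\mathbb E|\cdot|^p)^{1/p}$ gives

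$$
E^p\le c\big((E+\Lambda(x))^p-E^p\big).
$$

Thus $(1+1/c)^{1/p}E\le E+\Lambda(x)$, which is the claim. ∎

### Proof of Theorem 2

It remains to choose $S$. Applying a positive nondecreasing function to the distances between distinct points preserves ultrametricity. In particular, we may clip values to $[\min D,\max D]$, which increases no error. By compactness there is an optimal ultrametric $U^*$ with values in this interval. Let $\mathrm{OPT}=\|U^*-D\|_p$.

**The case $p=1$.** Let $S$ be the set of input values. For $t<\ell$, let $x^t_{ab}$ be the average of $\mathbf 1[U^*_{ab}>r]$ over $r\in[s_t,s_{t+1})$, and let $x^\ell=0$. This is a chain, and

$$
\Lambda(x)=\sum_{ab}\int_{s_1}^{s_\ell}\big|\mathbf 1[U^*_{ab}>r]-\mathbf 1[D_{ab}>r]\big|\,dr=\mathrm{OPT}.
$$

So the LP optimum is at most $\mathrm{OPT}$, and Proposition 10 gives the factor $\rho_1=c$.

**General $p$.** Let $N=\binom n2$. Let $D^-_{ab}$ be the minimum, over all $a$–$b$ paths, of the largest $D$-value on the path. This is an ultrametric with $D^-\le D$, and it is computable in polynomial time. Put $\Delta=\|D-D^-\|_\infty$. If $\Delta=0$, output $D$. Otherwise we use the standard estimate (compare [6])

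$$
\Delta/2\le\mathrm{OPT}\le N\Delta .
$$

The upper bound holds because $D^-$ is feasible. For the lower bound, note that $U^*$ and $D$ differ by at most $\mathrm{OPT}$ on every pair. So every $a$–$b$ path $\pi$ satisfies

$$
D_{ab}\le U^*_{ab}+\mathrm{OPT}\le\max_\pi U^*+\mathrm{OPT}\le\max_\pi D+2\,\mathrm{OPT}.
$$

Fix a rational $\gamma\in(0,1)$ and put $\eta=\gamma\Delta/(2N)$. Let $S$ consist of the positive multiples of $\eta$ that lie within $N\Delta+\eta$ of some input value. Then $|S|=O(N^3/\gamma)$.

Rounding $U^*$ up to multiples of $\eta$ gives an ultrametric with values in $S$. Its error is at most $\mathrm{OPT}+N\eta\le(1+\gamma)\mathrm{OPT}$.

If $p$ is not an integer, replace each coefficient $|s_t-D_{ab}|^p$ by a rational upper bound within a factor $1+\gamma$. Solving the LP then gives, in polynomial time, a chain with $\Lambda(x)\le(1+\gamma)^2\,\mathrm{OPT}$. For small enough $\gamma$, Proposition 10 gives the factor $\rho_p+\varepsilon$.

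Finally, $(1+1/c)^{1/p}-1\ge\frac1p\ln\frac{77}{67}$, so $\rho_p<7.19\,p$. Also $\rho_2=(\sqrt{77/67}-1)^{-1}<13.89$. ∎
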